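\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mtheorem}{Theorem}
\newtheorem{mcor}[mtheorem]{Corollary}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\def\rr{\mathbb{R}}
\def\zz{\mathbb{Z}}
\def\ve{\varepsilon}
\def\ol{\overline}
\def\wh{\widehat}
\def\wt{\widetilde}
\def\diff{\mathrm{Diff}}
\def\ce{\mathcal{E}}
\def\cc{\mathcal{C}}
\def\sa{\mathsf{A}}
\def\sn{\mathsf{N}}
\def\bv{\boldsymbol{v}}
\def\bw{\boldsymbol{w}}
\def\be{\boldsymbol{e}}

\title[$C^1$-density of finitely many physical measures]{$\boldsymbol{C^1}$-density of diffeomorphisms with finitely many physical measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

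\begin{abstract}
Let $M$ be a closed manifold of any dimension. We show that every element of $\mathrm{Diff}^1(M)$ is $C^1$-approximated by a diffeomorphism with finitely many physical measures whose basins cover Lebesgue almost all of $M$. This is the finiteness part of Palis' conjecture in the $C^1$-category. In particular, neither observable historic behavior nor the coexistence of infinitely many sinks holds throughout a non-empty $C^1$-open set.
\end{abstract}

\maketitle

\section{Introduction}

Historic behavior is the name given by Ruelle \cite{R01} to orbits without statistics. For a diffeomorphism $f$ of a closed Riemannian manifold $M$, the orbit of $x$ has historic behavior when the measures
\[
\delta_{x,f}^n=\frac1n\sum_{t=0}^{n-1}\delta_{f^t(x)}
\]
do not converge in the weak$^*$ topology. Takens' Last Problem \cite{T08} asks for persistent classes of systems in which such orbits are observable, that is, fill a set of positive Lebesgue measure.

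Colli and Vargas \cite{CV01} found observable historic behavior near a wild horseshoe. Kiriki and Soma \cite{KS17} proved that it is dense in Newhouse domains of $C^r$ surface diffeomorphisms, $2\le r<\infty$; see \cite{BB23,B22,KNS23} for other regularities and dimensions. Pluripotency \cite{KNS,KLNSV} refines these results by prescribing the statistics, and Soma and Tomizawa \cite{ST26} recently obtained a $C^1$-open set of strongly pluripotent diffeomorphisms with wild blender-horseshoes. In these works historic behavior appears after a perturbation, so it is obtained on a dense subset of an open set. They leave open whether it can hold on the whole open set.

The opposite expectation is expressed by Palis' conjecture \cite{P00}, according to which a dense set of systems has finitely many attractors, with physical measures whose basins cover almost every point. Finitely many physical measures are known to describe almost every orbit for smooth hyperbolic systems, for several partially hyperbolic classes \cite{BV00,ABV00}, and for generic partially hyperbolic surface endomorphisms \cite{Ts05}. On surfaces, Burguet \cite{Bu24} described almost every point with a positive exponent. The main obstacle to the general case is that infinitely many sinks are locally generic \cite{N79}, even in the $C^1$-topology \cite{BD99} and in parametrized families \cite{Be16}.

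In the present paper we prove the finiteness assertion of Palis' conjecture in the $C^1$-category, in every dimension and with no assumption on the dynamics. Hence the open-set version of Takens' Last Problem has a negative answer in this category.

Both small sinks and the wandering domains above arise from tangencies, at which an expansion is cancelled by a later contraction. We remove these cancellations along \emph{all} orbits by sawtooth perturbations, which we call laminates. A first perturbation makes the derivative grow on average outside the basins of finitely many sinks (Section \ref{S_first}). Further perturbations preserve this growth over longer and longer times (Section \ref{S_second}). Together with a weak random roughness at every scale, it separates orbits (Section \ref{S_sep}). An entropy argument then shows that a very small noise produces the same long-term statistics as a much larger one, and finiteness is inherited from a fixed noise (Section \ref{S_comp}).

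Several ideas have antecedents. Our perturbations act in the direction opposite to those of Ma\~n\'e and Bochi \cite{Bo02}. Randomizing the map to obtain physical measures is the approach of Tsujii \cite{Ts05}, and finiteness for a fixed noise goes back to Doeblin; see \cite{Ar00}. The comparison of successive scales is inspired by random walks in random environments \cite{BK91}. Lemma \ref{l_gp} is in the spirit of Kaloshin and Hunt \cite{KH07}, and Lemma \ref{l_sel} is a variant of Krieger's marker construction \cite{Kr82}.

\section{Physical measures and main theorem}

\begin{dfn}[Physical measure]
The \emph{basin} of an $f$-invariant probability measure $\mu$ is the set of points $x$ with $\delta^n_{x,f}\to\mu$. The measure is \emph{physical} if its basin has positive Lebesgue measure.
\end{dfn}

Our main result is as follows.

\begin{mtheorem}[$C^1$-density of finitely many physical measures]\label{mainthm}
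Let $M$ be a closed manifold. Every non-empty open subset of $\diff^1(M)$ contains a diffeomorphism $G$ with the following properties.
\begin{enumerate}[\rm(1)]
\item $G$ has finitely many physical measures, and their basins cover Lebesgue almost all of $M$.
\item $G$ has finitely many sinks. The largest Lyapunov exponents of all other ergodic measures have a common positive lower bound.
\end{enumerate}
\end{mtheorem}

The closure of a trapping region contains the support of one of these physical measures. So $G$ has only finitely many attractors. We also obtain the following at once.

\begin{mcor}
No non-empty open subset of $\diff^1(M)$ consists of diffeomorphisms with observable historic behavior, or of diffeomorphisms with infinitely many sinks.
\end{mcor}

In particular, the open set of \cite{ST26} contains a dense set of diffeomorphisms without observable historic behavior. Palis' conjecture also asks for stochastic and metric stability, which we do not address. Nor do we claim that the physical measures are ergodic. The diffeomorphism $G$ is only of class $C^1$, and our method says nothing about $C^r$-approximation for $r>1$.

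On the circle, Theorem \ref{mainthm} follows from the density of Morse--Smale diffeomorphisms. From now on $d=\dim M\ge2$.

\section{Fundamental settings}

\subsection{Noises and laminates}

Embed $M$ in $\rr^D$. For $x\in M$ and a small $\bv\in\rr^D$, we write $x+\bv$ for its nearest point in $M$. All our maps are obtained from a fixed map by adding a $C^1$-small sum of $\rr^D$-valued fields and then projecting to $M$. Derivatives at nearby points are compared as matrices on $\rr^D$. The resulting curvature errors are of the order of the distances involved and are absorbed in the errors displayed. Fix $\Gamma\ge1$ such that all these maps and their inverses are $e^\Gamma$-Lipschitz. The letter $C$ denotes constants independent of the levels $i,j$ used below.

In Section \ref{S_first} we choose open sets $W_0\Subset W$ such that $\ol W$ is mapped into $W_0$. All noises and laminates are tacitly multiplied by a fixed cutoff which vanishes on $W_0$ and equals $1$ near $M\setminus W$. \emph{Pseudo-orbits are always assumed to stay outside $W$.}

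Fix a smooth $\varphi:\rr^D\to[0,1]$ which equals $1$ on the ball of radius $\sqrt D$ and vanishes outside the double ball. A \emph{noise} of scale $r$ and strength $\beta$ is the random field
\[
\sn(x)=\beta r\sum_{z\in r\zz^D}\varphi\Bigl(\frac{x-z}r\Bigr)\xi_z,
\]
where the $\xi_z$ are independent and uniform in the unit ball. Its $C^1$-norm is at most $C\beta$. A point \emph{meets} the variables whose coefficients at that point are non-zero. Its \emph{own} variable is that of a nearest $z$, for which $\varphi=1$. Given all variables but the own variable of $x$, the point $y+\sn(x)$ has density at most $C(\beta r)^{-d}$. Adding a vector $\bv$ changes its law by at most $C|\bv|/(\beta r)$ in total variation.

For a unit covector $\eta$, the \emph{laminate} of slope $X=\bv\otimes\eta$, period $\rho$ and width $w$ is the field $\rho\,\psi((\eta(x)-c)/\rho)\bv$. Here $\psi$ is the sawtooth function with slopes $\pm1$ and corners at the integers, smoothed within distance $w/2$ of the corner hyperplanes. Elsewhere the derivative of the laminate is $\pm X$.

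Let $Z_w$ denote the $w$-neighborhood of $Z\subset\rr^D$. We call $Z$ \emph{$s$-thin} if $\mathrm{Leb}(Z_w\cap M)\le w^{1/2}/s$ for all $w>0$. Averaging over translations, we can and will place $J$ families of parallel hyperplanes with spacing $\rho$ so that their union is $(\rho/CJ)$-thin. This applies to corners of laminates and to faces of cubical grids.

\subsection{Stable products}

Let $(A_t)$ be $d\times d$ matrices with $\|A_t^{\pm1}\|\le e^\Gamma$, and put $A_{t,t'}=A_{t'-1}\cdots A_t$. A \emph{window} is an interval of times. It is \emph{$b$-stable} if
\[
\|A_{t,t'}\|\,\|A_{t',t''}\|\le e^b\|A_{t,t''}\|
\]
for all $t\le t'\le t''$ in it. The \emph{$b$-score} of the window $[t,t+m]$ is $\frac1m\log\|A_{t,t+m}\|$ if it is $b$-stable, and $-\Gamma$ otherwise. Every window of length $m$ is $2\Gamma m$-stable, and every score is at least $-\Gamma$.

\begin{lem}\label{l_stable}
Let $b\ge\log m+2\Gamma$, and consider windows of length at most $m$.
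\begin{enumerate}[\rm(1)]
\item If $[t,t']$ is $b$-stable and each $A_k$ is changed by at most $\delta\le e^{-5b}$, then $A_{t,t'}$ changes by at most $\delta e^{4b}\|A_{t,t'}\|$.
\item Let $(A_t)$ be $p$-periodic, and let $e^{\chi p}$ be the spectral radius of $A_{0,p}$. Then $\log\|A_{t,t'}\|=\chi(t'-t)+O(p+\log m)$. If some window of length $(d+1)p$ is $b$-stable, then all windows are $Kb$-stable, where $K=K(d)\ge2$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Expand the new product. By stability, a term with $k$ error factors has norm at most $(\delta e^{2b+\Gamma})^k\|A_{t,t'}\|$, and there are at most $m^k$ such terms.

(2) Put $\sa=A_{0,p}$ and $\varrho=e^{\chi p}$. The Schur form gives
\[
\varrho^k\le\|\sa^k\|\le Ck^d\varrho^{k-d+1}\|\sa\|^{d-1}\qquad(k\ge d),
\]
which proves the first assertion. Let the stable window start at $0$. Then $\|\sa^d\|\ge e^{-db}\|\sa\|^d$. Hence $\varrho\ge e^{-O(b)}\|\sa\|$ and $\log\|\sa^k\|=k\chi p+O(b)$. Set $\phi(t)=\log\|A_{0,t}\|$ for $0\le t<p$, and $\phi(t+p)=\phi(t)+\chi p$. Within one period, $\log\|A_{t,t'}\|=\phi(t')-\phi(t)+O(b)$. The upper bound extends to all windows by submultiplicativity. The lower bound extends by completing $A_{t,t'}$ to a power of $\sa$.
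\end{proof}

Changing matrices by $e^{-20\Gamma R}$ changes products of length at most $7R$ by a relative error less than $e^{-R}$. Such errors will be called \emph{negligible} and ignored.

\subsection{General position}

\begin{lem}\label{l_gp}
There is $C_0=C_0(d)$ with the following property. Let $L$ be large, $s\le e^{-4\Gamma L}$, $w=s^{L^{C_0}}$, and let $Z$ be $s$-thin. Add to a fixed map independent noises of strength at least $s$ at all dyadic scales in $[w,s]$. With probability at least $1-s$, the resulting map satisfies the following.
\begin{enumerate}[\rm(1)]
\item Every $w$-pseudo-orbit of length $L$ has at most $4d$ points in $Z_w$.
\item The points on closed $w$-pseudo-orbits of length at most $L$ form a set of measure at most $s$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $s_k=s^{A^k}$ for $k\le k_*=\lceil2\log_2L\rceil+4$, where $A=A(d)$ is large. Choose $C_0$ so that $w\le s_{k_*}^A$. A pseudo-orbit stays within $w/s$ of the orbit $(x_t)$ of its first point. Let $p_k$ be the first positive time in this segment with $|x_{p_k}-x_0|\le s_k$, or $\infty$ if there is none. The points $x_t$ with $t<p_k$ are $ss_k$-separated.

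If $p_k<p_{k+1}<\infty$, Euclid's algorithm gives a return within $s_k/s\le s_{k-1}$ at time $\gcd(p_k,p_{k+1})$. Thus $p_{k+1}\ge2p_{k-1}$. It follows that either $p_k=p_{k+1}<\infty$ for some $1\le k<k_*$, or $p_{k_*}=\infty$.

As long as the orbit of a prescribed point is $ss_k/2$-separated, the own variable of each new point at the scale about $s_k^2$ has not been met before. So the next point has conditional density at most $s_k^{-4d}$.

For (1), start the pseudo-orbit at its first visit to $Z_w$. In the first alternative, move $x_0$ to a net of mesh $s_{k+1}$. There are $O(s_{k+1}^{1/2-d}/s)$ possible net points near $Z$. Each has a separated orbit returning within $s_{k+1}/s$ with probability at most $CL(s_{k+1}/s)^ds_k^{-4d}$. For large $A$ the total is less than $s^3$.

In the second alternative, move $x_0$ to a net of mesh $w$. Each later visit to $Z_{3w/s}$ has conditional probability at most $w^{1/3}$. So $4d$ later visits occur for some net point with probability at most $Cw^{-d}L^{4d}w^{4d/3}<s^3$.

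Finally, a closed pseudo-orbit through a given point forces the first alternative, which for that point has probability less than $s^3$. Fubini's theorem and Markov's inequality give (2).
\end{proof}

\subsection{Selection along itineraries}\label{ss_sel}

Fix a cubical grid of mesh $s$. A \emph{word} is a finite sequence of cells meeting $M$. It is \emph{$p$-recurrent} if two of its cells, at distinct times at most $p$ apart, touch. The next lemma turns a random choice which usually works for a given word into a local rule which works for all words.

\begin{lem}\label{l_sel}
Suppose that a random object, called an entry, is good for each word of length $6R+1$ with probability at least $1/4$. Then there are a list of $J\le CR\log(1/s)$ entries and a shift-equivariant rule assigning an entry of the list to each time of each bi-infinite sequence of cells, with the following properties.
\begin{enumerate}[\rm(1)]
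\item The entry at $t$ depends only on the cells within time $R'=7RJ$ of $t$.
\item It is good for a subword covering $[t-R,t+R]$.
\item The maximal intervals with constant entry, called runs, have length at least $R$.
\end{enumerate}
\end{lem}
\begin{proof}
By a union bound, $J$ independent samples contain a good entry for every word with positive probability. Fix such a list. Inductively, let $T_k$ be the set of times $t$ which are more than $2R$ away from $T_1\cup\dots\cup T_{k-1}$ and for which the $k$-th entry is good on $[t-3R,t+3R]$. Every time is within $2R$ of $\bigcup T_k$. Give it the entry of the nearest such time, breaking ties to the left.
\end{proof}

In both applications, the entry is \emph{empty} with probability $1/2$, and the empty entry prescribes no perturbation. To each word realized by an orbit we attach the derivatives along one such orbit. All entries are declared good for the other words.

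\section{First perturbation}\label{S_first}

Fix a $C^\infty$ diffeomorphism $f$ in the given open set, with all periodic orbits hyperbolic, and a small $\ve>0$.

\subsection{A game of shears}

Let linear maps $A_1,\dots,A_n$ and a vector $\bv\ne0$ be given. At step $t$ we choose $X$ of rank at most one with $\|X\|\le\ve$, an opponent chooses a sign, and the current vector is multiplied by $A_t(I\pm X)$. Put $C_t=A_n\cdots A_t$, and let $\theta(C)$ be the ratio of the second singular value of $C$ to the first. We can force growth by the factor $e^\gamma$, where
\begin{equation}\label{e_game}
\gamma=\log\frac{\ve\|C_1\|}4+\frac12\sum_{t=2}^n\log\bigl(1+\ve^2\theta(C_t)^2\bigr).
\end{equation}
Indeed, a move replaces the current $\bv$ by $\bv\pm\ve|\bv|\bw$ for a unit vector $\bw$ of our choice. At the first step, pass if $|C_1\bv|\ge\ve\|C_1\||\bv|/4$, and otherwise take the direction most expanded by $C_1$. At step $t\ge2$, take $\bw$ with $C_t\bw\perp C_t\bv$ and $|C_t\bw|\ge\theta(C_t)\|C_t\|$. For either sign, $|C_t\bv|^2$ is multiplied by at least $1+\ve^2\theta(C_t)^2$.

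Let $\gamma_n(x)$ be the largest sum of the quantities \eqref{e_game} over partitions of the derivatives along $x,\dots,f^{n-1}(x)$ into consecutive stretches. We can force growth by $e^{\gamma_n(x)}$. The sequence $(\gamma_n)$ is continuous and superadditive. So the \emph{value} $\sup_n\frac1n\int\gamma_n\,d\mu$ of an invariant measure is lower semicontinuous and respects ergodic decompositions.

\begin{lem}\label{l_value}
There is a finite union of sinks and normally attracting circles such that, for any trapping neighborhood $W_0$ of it, there are $\lambda>0$ and $C$ with $\gamma_n\ge3\lambda n-C$ on all orbit segments outside $W_0$.
\end{lem}
\begin{proof}
Let $\mu$ be ergodic with value at most $0$. Its largest exponent is at most $0$. If it is negative, then $\mu$ is carried by a sink \cite{Ka80}. Suppose that it is zero, and lift $\mu$ to an ergodic measure on the projective bundle with $\int\log|Df\,\bv|=0$ for unit $\bv$.

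Every stretch of length $n$ satisfies $\gamma\ge\log|Df^n\bv|-\log(4/\ve)$. If stretches with $\gamma>\log|Df^n\bv|+\log(4/\ve)+1$ occurred with positive frequency, then cutting them out of a typical orbit would give a positive value. Hence, almost everywhere and for every $n$,
\[
\|Df^n\|\le C|Df^n\bv|,\qquad\sum_t\theta(C_t)^2\le C.
\]
Since $\theta(A)=\|\wedge^2A\|/\|A\|^2$, the first inequality makes $\theta$ submultiplicative up to a constant. By the second, every long stretch has a final part with $\theta$ as small as we like. Therefore $\theta(Df^n)$ decays exponentially, uniformly on the support of $\mu$. By \cite{BG09}, this is equivalent to a dominated splitting $E\oplus F$ with $\dim F=1$. By Theorem \ref{t_neutral}, the support is a union of normally attracting circles.

Only finitely many such attractors carry a measure of value at most $0$. Otherwise a limit measure would have an ergodic component of value at most $0$, and the basin of its attractor would meet infinitely many of the others. Thus all invariant measures outside $W_0$ have positive value. Finally, long segments outside $W_0$ with $\gamma_n\le o(n)$ would converge statistically to a measure of value at most $0$.
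\end{proof}

\subsection{Realization of the game}

\begin{prop}\label{p_first}
There is $\lambda>0$ such that, for every $m$, there are a smooth $g$ at $C^1$-distance $O(\ve)$ from $f$, open sets $W_0\Subset W$ with $g(\ol W)\subset W_0$, an arbitrarily large $L$ and $u>0$ with the following properties.
\begin{enumerate}[\rm(1)]
\item Every orbit in $W_0$ converges to one of finitely many hyperbolic periodic orbits.
\item Along every $u^2$-pseudo-orbit $(x_t)$ of length $L$, the mean of $\frac1m\log\|A_{t,t+m}\|$ is at least $3\lambda/2$, where $A_t=Dg(x_t)$.
\end{enumerate}
\end{prop}
\begin{proof}
Take a small $W_0$ in Lemma \ref{l_value}. A smooth perturbation in $W_0$ makes the circles Morse--Smale. The bound for one large $n$ is $C^1$-open. So, after decreasing $\lambda$, we have $\gamma_n\ge2\lambda n-C$ outside $W_0$ for all maps in a $C^1$-neighborhood of radius much larger than $\lambda$. Choose $p$ with $(m+C)/\sqrt p\ll\lambda$. Add to $W_0$ small trapping neighborhoods of the sinks of period at most $p$, and choose $W$.

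Next we arrange that all other orbits of period at most $p$ outside $W_0$ have an exponent at least $2\lambda$. Near each of their points, compose with
\[
x\longmapsto x+(e^{2\lambda}-1)\beta(|x|)\Pi x.
\]
Here $\Pi$ is the orthogonal projection onto the unstable space, and $\beta$ is a bump function with very small support and very small $|x|\beta'(|x|)$. The derivatives near the orbit remain uniformly hyperbolic. Since the change is also $C^0$-small, it creates no new orbit of period at most $p$.

Put $R=p^2$ and take a very fine grid. The empty entry is the only good entry for a $p$-recurrent word. Such a word follows a periodic orbit of period at most $p$. A non-empty entry marks cells independently with probability $p^{-1/2}$. It is good for a non-recurrent word if any $p$ consecutive times contain between $1$ and $2\sqrt p$ marks. By Chernoff's inequality, Lemma \ref{l_sel} applies. Take $L\gg pR'/\lambda$, apply Lemma \ref{l_gp} to the faces of the grid with negligible noises, and fix a successful outcome. Apply the rule to the itineraries of the resulting map. The marks divide each non-empty run, apart from its ends, into \emph{columns} of length at most $p$.

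For $k=1,\dots,p$ in turn, consider the points in the $k$-th place of their column. Add there a laminate realizing the $k$-th move of the game for that column. The earlier signs in the game are the signs of the earlier laminates along the backward orbit. We mollify the indicator functions involved, take the period far below all previous scales, and apply Lemma \ref{l_gp} to the corners. The width is the number $w$ of that lemma. The sets for different $k$ are disjoint, so the cutoffs can be chosen with sum at most $1$. The total $C^1$-change is therefore $O(\ve)$.

For small $u$, all but $O(pR')$ times of a pseudo-orbit of length $L$ are more than $R'$ away from its ends and from its visits to the exceptional neighborhoods of faces and corners. At these times, the derivatives along a column form a play of the game. So a column of length $n$ has product of norm at least $e^{2\lambda n-C}$. Passing to windows of length $m$ loses $O(m)$ per column by submultiplicativity. Empty runs follow periodic orbits with exponent at least $2\lambda$, and each end of a run loses $O(p)$. This proves (2).
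\end{proof}

\section{Second perturbations by cutting operations}\label{S_second}

\subsection{The inductive property}

Take $j_0$ large in terms of $\lambda$, $\Gamma$ and $\ve$. For $j\ge j_0$, set
\begin{gather*}
m_j=(j!)^{11},\quad \ell_j=m_j/j^{10},\quad n_j'=j^4\ell_j,\quad n_j=j^5\ell_j,\quad p_j=j^8\ell_j,\\
R_j=j^2m_{j+1},\qquad b_{j_0}=2\Gamma m_{j_0},\qquad b_{j+1}=4K\Gamma(b_j+j^2\ell_j).
\end{gather*}
For large $j$ we have $\ell_{j-1}\le b_j\le Cj^2\ell_{j-1}$. We construct random smooth maps $g_j$ and deterministic numbers $L_{j-1}\ge j^2m_j$ and $u_j\le e^{-L_{j-1}}$ such that $Dg_j$ is $u_j^{-5}$-Lipschitz. On an event of positive probability, the following will hold for all $j$.

\medskip\noindent
$(\mathrm I_j)$\quad \emph{Along every $u_j^2$-pseudo-orbit of $g_j$ of length $L_{j-1}$, the windows of length $m_j$ have mean $b_j$-score at least $\lambda+C_1\sum_{k\ge j}k^{-2}$ for the matrices $Dg_j$.}
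\medskip

Here $C_1$ depends only on $\Gamma$ and $M$. We take $g_{j_0}$ from Proposition \ref{p_first} with $m=m_{j_0}$. This also fixes $W_0$ and $W$.

\subsection{Cuts}

At level $j$ we use a grid of mesh $s_j=u_j^6e^{-50\Gamma R_j}$, words of length $6R_j+1$, and the matrices $A_t$ given by $Dg_j$. These are constant on cells up to negligible errors.

A non-empty entry independently assigns to each cell one of the \emph{classes} $1,\dots,Q$, where $Q=j^8$, each with probability $1/p_j$, and otherwise no class. It also contains one matrix $X=\alpha\,\bv\otimes\eta$, where $\bv,\eta$ are uniform unit vectors and $\alpha$ is uniform in $[0,j^{-2}]$. A time whose cell has a class is a \emph{cut}. We write $A^c$ for any sequence obtained by replacing $A_t$ with $A_t\pm X$ at the cuts of classes at most $c$. The signs are arbitrary and may differ from cut to cut.

The entry is \emph{good} if it is empty exactly when the word is $p_j$-recurrent, and the following hold.
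\begin{enumerate}[({G}1)]
\item Any $p_j$ consecutive times contain at most $j^2$ cuts of each class.
\item A $b_j$-stable window of length $m_j$ is $2b_j$-stable for every $A^c$, and its score drops by at most $j^{-2}$.
\item For every $A^Q$, the $(b_{j+1}-2)$-score of a window of length $m_{j+1}$ is at least the mean $b_j$-score for $A$ of its subwindows of length $m_j$, minus $Cj^{-2}$.
\end{enumerate}

\begin{lem}\label{l_cut}
The entry is good for each word with probability at least $1/4$.
\end{lem}
\begin{proof}
Along a recurrent word the matrices are periodic, with period at most $p_j$, up to negligible errors. If some window of length $m_j$ is $b_j$-stable, then Lemma \ref{l_stable}\,(2) gives (G3) for the empty entry. Otherwise all old scores equal $-\Gamma$, and (G3) is trivial.

In a non-recurrent word, any $p_j$ consecutive cells are distinct. Note that $\log R_j=O(j\log j)$. So, with probability $1-o(1)$, a non-empty entry satisfies (G1) and has a cut in every $j^2\ell_j$ consecutive times. Fix such classes.

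Consider a window $[t,t']$ of length at most $m_{j+1}$. Deleting its $k\le j^C$ cuts of classes at most $c$ leaves pieces with products $B_0,\dots,B_k$. We claim that, with probability $1-o(1)$,
\begin{equation}\label{e_pieces}
e^{-j^{C}}\prod_l\|B_l\|\le\|A^c_{t,t'}\|\le e^{j^{C}}\prod_l\|B_l\|
\end{equation}
for all windows, all $c$ and all signs. The upper bound is clear. As a polynomial in $\alpha$, the product has leading coefficient
\[
\pm\,B_k\bv\otimes\eta B_0\prod_{0<l<k}\eta(B_l\bv).
\]
With probability $1-o(1)$, for all possible pieces, the factor involving $B_l$ has size at least $R_j^{-10}\|B_l\|$. Take a matrix element with largest leading coefficient. Over all windows, classes and signs, these scalar polynomials have at most $e^{j^C}$ roots. With probability $1-o(1)$, $\alpha$ is at distance at least $e^{-2j^C}$ from all of them. This proves the lower bound, with a larger $C$.

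By \eqref{e_pieces}, if all pieces are $b$-stable, then the window is $(b+j^{C})$-stable for $A^c$, again enlarging $C$. Since $\prod\|B_l\|\ge e^{-k\Gamma}\|A_{t,t'}\|$, we obtain (G2).

For $c=Q$ the pieces have length at most $j^2\ell_j$, so they are $2\Gamma j^2\ell_j$-stable. This gives the stability in (G3). The logarithmic norm of a window of length $m_j$ is at most the sum of $\log\|B_l\|$ over the pieces inside it, plus $O(j^2\ell_j)$. Averaging over these windows and using \eqref{e_pieces} gives the score in (G3).
\end{proof}

\subsection{Construction of $g_{j+1}$}\label{ss_construct}

Let $R'$ be given by Lemma \ref{l_sel}, taking for $J$ its upper bound. Put $L=L_j=j^{10}(R'+L_{j-1})$ and $\Phi(s)=s^{L^{C_0}}$. Define
\begin{gather*}
\sigma_j=\Phi(s_j^L),\qquad h_j=\sigma_j^5,\qquad \rho_1=h_j^2,\\
w_c=\Phi(\rho_c^2),\qquad \rho_{c+1}=w_c^2,\qquad u_{j+1}=w_Q.
\end{gather*}
Since $L\le(\log s_j^{-1})^C$, the numbers $y_j=\log\log u_j^{-1}$ satisfy $y_{j+1}\le Cj^8(y_j+j^2)$. Hence
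\begin{equation}\label{e_size}
\log\log u_j^{-1}=O((j!)^9).
\end{equation}

The \emph{noises of level $j$} are independent noises $\sn_r$ at all dyadic scales $r\in[u_{j+1}^4,u_j^4)$, and one more independent noise $\zeta_j$ of scale $h_j$. All have strength
\[
\beta_j=e^{-jb_{j+1}}/(C\log u_{j+1}^{-1}),
\]
so their total $C^1$-norm is at most $e^{-jb_{j+1}}$. We have $\beta_j\ge s_j^L$. By \eqref{e_size}, also $\beta_j\ge e^{-2n_j'}$ for large $j$.

Let $\wh g_j=g_j+\sum_{r\ge\sigma_j^2}\sn_r$, and apply the rule of Lemma \ref{l_sel} to its itineraries. For each entry of the list and each class $c$, consider the set of points having this entry and a cell of this class. Mollify its indicator at scale $\sigma_j^2$, and multiply it by the laminate with the slope $X$ of the entry, period $\rho_c$ and width $w_c$. Add all these fields to $g_j$, and call the result $\ol g_j$. Since the cutoffs have sum at most $1$, this change has $C^1$-norm $O(j^{-2})$. All choices are made measurably. Finally set
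\[
g_{j+1}=\ol g_j+\zeta_j+\sum_r\sn_r,\qquad G=\lim_{j\to\infty}g_j.
\]
The limit is a $C^1$-diffeomorphism at distance $O(\ve)$ from $f$. It equals $g_{j_0}$ on $W_0$ and maps $\ol W$ into $W_0$.

We stress that $\ol g_j$ is determined by $\wh g_j$. In particular, \emph{it is independent of $\zeta_j$ and of the noises of scale below $\sigma_j^2$.}

We apply Lemma \ref{l_gp} to the faces of the grid, with $w=\sigma_j$, and to the corners of each class $c$, with $w=w_c$. Each time we condition on the coarser fields. The laminates of classes at most $c$ belong to the fixed map in the application to class $c$, and everything added later has $C^0$-norm less than $w/2$. Let $\ce_j$ be the event that all these applications succeed at all levels up to $j$. Level $j$ fails with probability at most $2s_j$. So $\ce=\bigcap_j\ce_j$ has positive probability.

Assume $\ce_j$, fix $0\le c\le Q$, and consider a pseudo-orbit $(x_t)$ of $g_{j+1}$ of length $L$ with jumps at most $\min(\sigma_j^4,w_c^{3/2})$, where $w_0=1$. Call a time \emph{spoiled} if it is within $R'$ of an end, of a visit to the $\sigma_j$-neighborhood of a face, or of a visit to the $w_{c'}$-neighborhood of a corner of a class $c'\le c$. There are
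\begin{equation}\label{e_spoiled}
O(QR')=O(L/j^2)
\end{equation}
spoiled times. At an unspoiled time $t$, all points within $2\sigma_j^2$ of $x_t$ share the itinerary of the pseudo-orbit for $R'$ steps in both directions. So the cutoffs are constant near $x_t$, and the laminates of classes at most $c$ change the derivative to $A^c_t$.

Take $c=Q$. Only a fraction $O(j^{-2})$ of the windows of length $m_{j+1}$ contain a spoiled time or an end of a run. For the others (G3) applies, and by Lemma \ref{l_stable}\,(1) the noises do not harm a stable window. Thus $(\mathrm I_j)$ implies $(\mathrm I_{j+1})$, and the latter holds for the matrices $D\ol g_j$ as well as for $Dg_{j+1}$.

\subsection{Growth at every scale}\label{ss_growth}

Let $i$ be large, $L=L_i$ and $r\in[h_{i+1}^{3/2},\sigma_i^4]$. Set
\[
r^\pm=re^{\pm10\Gamma L},\qquad
j=\begin{cases}i&\text{if }r\ge u_{i+1}^3,\\ i+1&\text{if }r<u_{i+1}^3.\end{cases}
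\]
Given a sequence $(x_t)$, a \emph{block} is a window of length at most $n_j$. A block $[t,t']$ is \emph{regular} if it is $Kb_j$-stable for some matrices $A_k$ satisfying
\begin{equation}\label{e_regular}
|\ol g_i(y)-\ol g_i(y')-A_k(y-y')|\le e^{-jb_j}|y-y'|+r^-
\end{equation}
for $y,y'$ within $r^+$ of $x_k$. Its \emph{gain} is then $\log\|A_{t,t'}\|$, which is well defined up to $o(1)$ by Lemma \ref{l_stable}\,(1). The gain of any other block is $-\Gamma(t'-t)$. These notions depend only on $(x_t)$ and $\ol g_i$.

\begin{prop}\label{p_growth}
On $\ce_i$, every $\max(r,u_{i+1}^3)$-pseudo-orbit $(x_t)$ of $g_{i+1}$ satisfies the following.
\begin{enumerate}[\rm(1)]
\item Suppose that $|x_{t+p}-x_t|\le r^+$, where $1\le p\le2n_j$. Then \eqref{e_regular} holds for $|k-t|\le4n_j$ with a $p$-periodic sequence $(A_k)$. For this sequence $\chi\ge\lambda/2$, and all windows of length at most $m_j$ are $Kb_j$-stable.
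\item If a segment of length $L$ is divided into blocks of length $n_j$ and a last shorter block, then the gains have sum at least $\lambda L/2$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Repeat $x_t,\dots,x_{t+p-1}$ periodically. This is a $u_j^2$-pseudo-orbit of $g_j$, which the given one follows closely for $|k-t|\le4n_j$. If $j=i+1$, use the matrices $D\ol g_i$ along it, noting that $D\ol g_i$ is $C/u_{i+1}$-Lipschitz. If $j=i$, all words read near these points are $p_i$-recurrent. So the entry is empty and $\ol g_i=g_i$ there, and we use $Dg_i$. In both cases, $(\mathrm I_j)$ and Lemma \ref{l_stable}\,(2) give the assertion.

(2) Apart from $2n_j$ times, a stable window of length $m_j$ consists of stable blocks. The sum of their logarithmic norms is at least that of the window minus $O(n_j)$. For $j=i+1$, averaging this over the windows and using $(\mathrm I_{i+1})$ proves (2).

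For $j=i$, let $c$ be the largest index with $w_c^{3/2}\ge r$. The laminates of classes greater than $c+1$ have $C^0$-norm less than $r^-/2$, and $r^+<w_c/2$. So \eqref{e_regular} holds with $A^c_k$ at each unspoiled time which is not a cut of class $c+1$. By $(\mathrm I_i)$, (G2) and \eqref{e_spoiled}, the mean $2b_i$-score for $A^c$ is at least $\lambda-o(1)$. By (G1), only a fraction $O(1/i)$ of the blocks contain a cut of class $c+1$. The same averaging proves (2).
\end{proof}

\section{Separation of random orbits}\label{S_sep}

Put $\tau_i=\lceil\exp((i!)^{10})\rceil$. By \eqref{e_size}, for fixed $a\ge0$ and large $i$,
\begin{equation}\label{e_tau}
(\log h_{i+1}^{-1})^3\le\tau_i,\qquad\tau_i^{100}\le\tau_{i+1},\qquad\log\tau_{i+a}=o(b_i).
\end{equation}
We call the collection of all noises used to build $G$ the \emph{environment}. For measures, $\|\cdot\|$ denotes the total variation distance, normalized to be at most $1$ between probabilities.

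Let $g_i^*$ be $g_i$ plus the noises $\sn_r$ of level $i$ with $r\ge h_i^2$. Let $P_i$ be the Markov kernel
\[
x\longmapsto g_i^*(x)+\zeta_i'(x),
\]
where $\zeta_i'$ is a fresh copy of $\zeta_i$ at each step. A path entering $W$ is sent to an absorbing state. The kernel $P_{i+1}$ uses the fixed field $\zeta_i$. Replacing this field by fresh copies gives a kernel $\wt P_i$. The field $g_{i+1}^*-g_i^*-\zeta_i$ is independent of $\zeta_i$ and has size $O(h_i^2)$. Hence
\begin{equation}\label{e_tilde}
\|\wt P_i(x,\cdot)-P_i(x,\cdot)\|\le h_i^{1/2}.
\end{equation}

A \emph{hybrid path} $(X_t)$ follows $P_{i+1}$, except on one possibly empty interval of times $t\ge\tau_i$, on which it follows $\wt P_i$. Two points of $M\setminus W$ are \emph{close} if their distance is at most $10\sqrt D\,h_i$. Points which are not close meet no common variable of $\zeta_i$.

\begin{prop}\label{p_sep}
Fix $a\ge0$.
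\begin{enumerate}[\rm(1)]
\item For almost every environment in $\ce$, the following holds for all large $i$. For every starting point, every hybrid path, every $y$ and every $t\in[\tau_i,\tau_{i+a}]$, the probability that $X_t$ is close to $y$ or to an earlier point of the path is at most $3e^{-b_i}$.
\item Start a $P_{i+1}$-path from normalized Lebesgue measure, and let the environment be random. For large $i$, the probability that $\ce_i$ holds and two of the first $\tau_{i+a}$ points are close is at most $e^{-b_i}+s_i$.
\end{enumerate}
\end{prop}
\begin{proof}
We first work with a random environment, conditioned on $\wh g_i$. Let $\Sigma$ consist of $y$ and of the points of at most $\tau_i$ paths run earlier in the same environment. All estimates are conditional on those paths. With $r,j$ as in Subsection \ref{ss_growth}, let $\Delta_t$ be the distance from $X_t$ to
\[
\Sigma\cup\{X_k\,;\,k\ne t,\ k\le t+n_j'\},
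\]
where absorbed points are omitted.

\smallskip
\emph{Step 1: one block.} Take a block $[t,t']$ and $r'\in[re^{-3\Gamma L},re^{3\Gamma L}]$. We say that the block \emph{fails} if Proposition \ref{p_growth}\,(1) is valid for the near-returns in $[t,t+2n_j]$, but
\[
\Delta_t\ge r',\qquad\Delta_{t'}<r'\exp(\text{gain}-3n_j').
\]
We claim that this has probability at most $e^{-2b_i}$.

Let $\xi$ be the own variable of $X_t$ in the noise $\sn_{r''}$ of a dyadic scale $r''$ just below $r'/(10\sqrt D)$. Its strength $\beta$ is at least $e^{-2n_j'}$. If $\Delta_t\ge r'$, then neither $\Sigma$ nor the past of $X_t$ meets $\xi$. Condition on all other variables, including the fresh ones. Then $X_t$ is fixed and $\xi$ is uniform.

Fix also whether the block is regular, the integer part of its gain, and the point of $\Sigma$ or the time $k$ responsible for the failure. Let $\Xi$ be the set of values of $\xi$ giving such a failure. By \eqref{e_tau}, it suffices to show that $\Xi$ has probability at most $e^{-3b_i}$.

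Take $\xi^0,\xi\in\Xi$, put $\be=\beta r''(\xi-\xi^0)$, and let $\delta_k$ be the difference of the two paths. It stays far below $r^+$ for $2n_j$ steps.

If the block is not regular, it has no near-return. So $\xi$ acts only at time $t$, and the responsible point does not depend on $\xi$. The bi-Lipschitz bound shows that $\Xi$ has probability at most $Ce^{-3n_j'}/\beta\le Ce^{-n_j'}$.

Suppose that the block is regular for $\xi^0$, with matrices $A_k$. Then $\delta_t=0$ and
\[
\delta_{k+1}=(A_k+E_k)\delta_k+\varphi_k\be+O(r^-),
\]
where $\|E_k\|\le e^{-(j-2)b_j}$, $\varphi_t=1$ and $0\le\varphi_k\le1$. Since $\Delta_t\ge r'$, we have $\varphi_k=0$ for $t<k\le t+n_j'$. If $\varphi_k\ne0$ at a later time, there is a near-return, so $\|A_{t,k}\|\ge\frac12e^{\lambda n_j'/2}$. By stability, the effect of this later term is smaller than that of the first by a factor $e^{Cb_j-\lambda n_j'/2}$ in operator norm. With Lemma \ref{l_stable}\,(1), we obtain
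\begin{equation}\label{e_delta}
|\delta_k-A_{t+1,k}\be|\le e^{-jb_j/2}\|A_{t+1,k}\|\,\beta r''.
\end{equation}
If the responsible point is in $\Sigma$ or has time at most $t$, then $|\delta_{t'}|\le Cr'e^{-3n_j'}\|A_{t+1,t'}\|$. So \eqref{e_delta} confines $\Xi$ to a slab of width $Ce^{-jb_j/2}$.

Otherwise $X_{t'}$ is near $X_k$ with $k>t$. Use the periodic matrices of period $p=|k-t'|$, for which \eqref{e_delta} holds up to time $\max(k,t')$. Put $B=A_{t+1,\min(k,t')}$ and $\sa=A_{t+1,t+1+p}$. Up to sign, the linear part of $\delta_k-\delta_{t'}$ is $B(\sa-I)\be$.

Let $l\ge1$ be least with $e^{\lambda lp/2}\ge2e^{Kb_j}$. Stability gives $\|B\sa^l\|\ge2\|B\|$. Moreover
\[
B\sa^l-B=B(\sa-I)(I+\dots+\sa^{l-1}),\qquad(l-1)p\le Cb_j.
\]
Hence $\|B(\sa-I)\|\ge e^{-Cb_j}\max(\|B\|,\|B\sa\|)$. Now \eqref{e_delta} confines $\Xi$ to a slab of width $e^{Cb_j-jb_j/2}$. This proves the claim.

\smallskip
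\emph{Step 2: passage through the scales.} The fresh noise alone gives $\Delta_1\ge2h_{i+1}^{3/2}$, except with probability $h_{i+1}^{1/4}$. Call the path \emph{exceptional} if this inequality is false or some block fails for dyadic $r,r'$. By \eqref{e_tau}, this has probability at most $e^{-b_i}$.

Suppose that $\ce_i$ holds and the path is not exceptional. Divide time into stretches of length $L$, and in each take for $r$ the current lower bound for $\Delta$. By Proposition \ref{p_growth} and $n_j'/n_j=1/j$, a complete stretch multiplies this bound by at least $e^{\lambda L/4}$. Within a stretch it changes by a factor at most $e^{3\Gamma L}$.

Unless the path is absorbed, the bound therefore reaches $\sigma_i^4/2$ well before time $\tau_i$. From then on we reset it to this size at the start of each stretch. At this scale the jumps made by $\wt P_i$ are allowed in Proposition \ref{p_growth}. Using a final short block, we get
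\[
\Delta_t\ge\tfrac12\sigma_i^4e^{-3\Gamma L}\gg h_i\qquad(\tau_i\le t\le\tau_{i+a}).
\]
For (2), take $\Sigma=\emptyset$. By Lemma \ref{l_gp}\,(2), $\Delta_0\ge\sigma_i^4$ except with probability $s_i$. So the last bound holds from time $0$.

\smallskip
\emph{Step 3: a fixed environment.} Run $q=\lceil(\log h_{i+1})^2\rceil$ independent paths in the same environment, one after another. Being exceptional is determined by the paths run so far and by $\ol g_i$. So all $q$ paths are exceptional with probability at most $e^{-qb_i}$. By Markov's inequality, the environments in $\ce_i$ for which the event in (1) has probability greater than $2e^{-b_i}$ have measure at most $2^{-q}$. This remains true with twice the radius in the definition of closeness.

Sum over the times, the hybrid intervals, and $X_0,y$ in a net of mesh $h_{i+1}^2$. The total is summable in $i$. Moving $X_0$ to the net changes the law of the rest of the path by at most $h_{i+1}^{1/2}$. The Borel--Cantelli lemma gives (1).
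\end{proof}

\section{Comparison of noises}\label{S_comp}

\subsection{Insertion of a larger noise}

Set
\[
\ol P_{i,a}=\frac1{\tau_{i+a}}\sum_{k=1}^{\tau_{i+a}}P_i^k.
\]

\begin{prop}\label{p_insert}
Fix $a\ge0$. For almost every environment in $\ce$, all large $i$ and every $x$, there is a probability measure $\nu_x$ with
\[
\|\ol P_{i+1,a}(x,\cdot)-\nu_x\ol P_{i,a}\ol P_{i+1,a}\|\le\tau_{i+a}^{-2}.
\]
\end{prop}
\begin{proof}
Write $P=P_{i+1}$, $\ol P=\ol P_{i+1,a}$, $\tau=\tau_{i+a}$, $T=\tau_{i+a+1}$ and $\delta=\tau^{-3}$. Fix $x$ and $k\le\tau$, and choose $t$ uniformly in $[1,\tau^{20}]$.

We first show that, in \emph{every} environment, a $P$-path from $x$ satisfies
\begin{equation}\label{e_info}
\mathrm{Prob}\bigl(\|\ol P(X_{t+\tau_i+k},\cdot)-\ol P(X_t,\cdot)\|>\delta\bigr)\le\delta/2.
\end{equation}
The measures $\mathsf m_l=P^{2\tau^{20}-l}\ol P(X_l,\cdot)$ form a martingale and are within $2\tau^{20}/T$ of $\ol P(X_l,\cdot)$. Their relative entropies with respect to volume plus the absorbing atom range in an interval of length $C\log h_{i+1}^{-1}\le\tau$. So the expected entropy increment over $\tau_i+k\le2\tau$ steps, averaged in $t$, is at most $2\tau^{-18}$. Pinsker's and Chebyshev's inequalities give \eqref{e_info}.

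A \emph{sample} consists of $t$ and a path which follows $P$ for $t+\tau_i$ steps and then $\wt P_i$ for $k$ steps, ending at $Y$. The points at which $\wt P_i$ is applied are \emph{inserted}. The sample is \emph{bad} if $\|\ol P(Y,\cdot)-\ol P(X_t,\cdot)\|>3\delta$.

Take $q=\lceil(\log h_{i+1})^2\rceil$ independent samples. Call them \emph{separated} if the following hold.
\begin{enumerate}[(i)]
\item No inserted point is close to any other point of the $q$ paths.
\item From each of the points $X_t$ and $Y$, a $P$-path comes close to an inserted point within $T$ steps with probability at most $\delta$.
\end{enumerate}
Suppose that Proposition \ref{p_sep}\,(1) holds with $a+2$, and that a sample is bad with probability at least $\delta$. Each collision in (i) or (ii) involves at most two samples and has probability at most $3e^{-b_i}$. For a continuation from $X_t$, this follows by applying the proposition to the sample restarted at $X_t$. A continuation from $Y$ extends the hybrid path, so the proposition applies directly. Conditioning on all samples being bad multiplies these probabilities by at most $\delta^{-2}$. By \eqref{e_tau} and Markov's inequality, the samples are all bad and separated with probability at least $\delta^q/2$.

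Now let $\zeta_i$ be random, the rest of $g_{i+1}^*$ being fixed. For separated samples, exchange each variable of $\zeta_i$ met by an inserted point with the fresh variable used there. By (i), the same $q$ paths become $P$-paths in the new environment. The exchange is piecewise a permutation of identically distributed coordinates, and the permutation can be read from the new paths. So it is injective and preserves probability.

By (ii), the exchange moves $\ol P(X_t,\cdot)$ and $\ol P(Y,\cdot)$ by at most $\delta$ each. So bad samples turn into the event in \eqref{e_info}. Thus the samples are all bad and separated with total probability at most $(\delta/2)^q$. It follows that the environments considered in the preceding supposition have measure at most $2^{1-q}$.

Sum over $k$ and over $x$ in a net of mesh $h_{i+1}^2$, and apply the Borel--Cantelli lemma. For large $i$, all these samples are bad with probability less than $\delta$. Let $\nu_x$ be the law of $X_{t+\tau_i}$, which does not depend on $k$. The mean of $\ol P(X_t,\cdot)$ is within $\tau^{20}/T$ of $\ol P(x,\cdot)$. Hence
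\[
\|\nu_x\wt P_i^k\ol P-\ol P(x,\cdot)\|\le5\delta.
\]
Use \eqref{e_tilde}, average over $k$, and pass from the net to all $x$ as before.
\end{proof}

\subsection{Finitely many statistics}

The \emph{overlap} of two probability measures is $1-\|\mu-\mu'\|$. It is jointly concave and does not decrease under a Markov kernel. Let $\cc_i(N,a)$ be the following statement.

\medskip
\emph{Among any $N+1$ states, there are two whose images under $\ol P_{i,a}$ have overlap at least $1/\tau_{i+a}$.}
\medskip

\begin{lem}\label{l_N}
For almost every environment in $\ce$, there are $N\ge1$ and $a\ge0$ such that, for all large $i$, $\cc_i(N,a)$ holds and $\cc_i(N-1,a+4)$ does not.
\end{lem}
\begin{proof}
For one large $i$, continuity in total variation shows that all $\ol P_{i,0}(x,\cdot)$ lie within $1/10$ of the convex hull of finitely many measures, say $N_0$. By Proposition \ref{p_insert}, this passes to the next level with the same $N_0$ and the additional error $\tau_i^{-2}$. So it holds at all later levels with error $1/5$. By compactness of the simplex of coefficients, $\cc_i(N_1,0)$ holds for some $N_1$ and all large $i$.

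Let $N$ be least such that, for some $a$, $\cc_i(N,a)$ holds for infinitely many $i$. It remains to show that $\cc_i(N,a)$ implies $\cc_{i+1}(N,a)$ for large $i$. Given $x_0,\dots,x_N$, sample one point from each $\nu_{x_l}$. By concavity, two of the measures $\nu_{x_l}\ol P_{i,a}$ have overlap at least $(N+1)^{-2}/\tau_{i+a}$. Proposition \ref{p_insert} completes the proof.
\end{proof}

Fix a dense sequence $(\phi_k)$ in the unit ball of $C^0(M)$, and extend each $\phi_k$ by $0$ at the absorbing state.

\begin{lem}\label{l_lln}
Let $i$ be large in terms of $N,a$, and suppose that $\cc_i(N,a)$ holds and $\cc_i(N-1,a+4)$ does not. Then there are probability measures $\mu_1,\dots,\mu_N$, depending only on $g_i^*$, with the following property. From any starting point, with probability at least $1-1/\tau_i$, a $P_i$-path satisfies
\begin{equation}\label{e_lln}
\Bigl|\frac1n\sum_{t<n}\phi_k(X_t)-\int\phi_k\,d\mu_l\Bigr|\le\frac3{\tau_i}
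\qquad(k\le i,\ \ \tau_{i+a+1}\le n\le\tau_{i+a+2})
\end{equation}
for some $l$ independent of $k$ and $n$.
\end{lem}
\begin{proof}
Write $P=P_i$, $\ol P=\ol P_{i,a}$, $\tau=\tau_{i+a}$ and $\vartheta=1/\tau_{i+a+4}$. There are $N$ measures $\mu_l=\ol P_{i,a+4}(z_l,\cdot)$ with pairwise overlaps less than $\vartheta$. They satisfy $\|\mu_lP^t-\mu_l\|\le t\vartheta$. Call two states \emph{linked} if their $\ol P$-images have overlap at least $1/\tau$. By concavity, independent samples from different $\mu_l$ are linked with probability $O(\tau^2\vartheta)$. So $\cc_i(N,a)$ has two consequences.
\begin{enumerate}[(i)]
\item For every $x$, $\ol P(x,\cdot)$ has overlap at least $1/(2N\tau)$ with some $\mu_l\ol P$.
\item For $k\le\tau^2$, two independent samples from $\mu_l\ol P^k$ are linked except with probability $\vartheta^{1/2}$.
\end{enumerate}
Let $\nu$ be a signed measure of total mass zero with $|\nu|\le2\mu_l\ol P^k$, and let $\alpha$ be the mass of its positive part. Pair its positive and negative parts independently. By (ii), the positive part of $\nu\ol P$ has mass at most
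\[
(1-1/\tau)\alpha+4\vartheta^{1/2}/\alpha.
\]
It also has mass at most $\alpha$. So, starting from $k=0$, this mass is at most $\vartheta^{1/5}$ after $\tau^2$ iterations.

Let $\phi$ be one of $\phi_1,\dots,\phi_i$, and put $\ol\phi=\ol P^{\tau^2}\phi$. Take for $\nu$ the measure $\mu_l$ multiplied by the centered sign of $\ol\phi-\int\ol\phi\,d\mu_l$. We get
\[
\int\Bigl|\ol\phi-\int\phi\,d\mu_l\Bigr|\,d\mu_l\le C\vartheta^{1/5}.
\]

Observe the path at times with independent increments uniform in $[1,\tau]$. By (i), at each observation we can stop, with conditional probability at least $1/(2N\tau)$, in such a way that the stopped law is dominated by some $\mu_l\ol P$. We stop within $\tau^2$ observations, except with probability $e^{-\tau/2N}$. Apply Markov's inequality and a union bound over the observations and the later times. Except with probability $1/(2\tau)$, there is $l$ such that
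\[
\Bigl|\ol\phi(X_t)-\int\phi\,d\mu_l\Bigr|\le\frac1\tau\qquad(\tau^3\le t\le\tau_{i+a+2})
\]
for all our functions $\phi$.

Finally, $\phi-\ol\phi=\psi-P\psi$ for a function $\psi$ bounded by $\tau^3$. So $\sum_{t<n}(\phi-\ol\phi)(X_t)$ is within $2\tau^3$ of a martingale with increments at most $2\tau^3$. Since $n\ge\tau^{100}$, Azuma's inequality gives \eqref{e_lln}.
\end{proof}

\subsection{Proof of Theorem \ref{mainthm}}

\begin{proof}[Proof of Theorem \ref{mainthm}]
We show that $G$ has the required properties for almost every environment in $\ce$. By Proposition \ref{p_first}\,(1), almost every orbit entering $W$ converges to one of finitely many sinks, because stable manifolds of saddles have measure zero. The other orbits avoid $\ol W$.

Fix $N,a$ and a large $i$. Choose the environment at random, and the starting point according to Lebesgue measure. For $k\ge i$, let $\pi_k$ be the probability of the following event: $\ce_{k-1}$ and the hypotheses of Lemma \ref{l_lln} at level $i$ hold, but a $P_k$-path violates the conclusion \eqref{e_lln} of level $i$. Then $\pi_i\le1/\tau_i$.

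On the event that no two of its points are close, a $P_{k+1}$-path uses each variable of $\zeta_k$ at most once. After averaging over $\zeta_k$, it has there the same law as a $\wt P_k$-path. The event $\ce_{k-1}$ and the map $g_i^*$ are independent of $\zeta_k$. So Proposition \ref{p_sep}\,(2) and \eqref{e_tilde} give
\[
\pi_{k+1}\le\pi_k+e^{-b_k}+s_k+\tau_{i+a+2}\,h_k^{1/2}.
\]
Thus $\pi_k\le2/\tau_i$ for all $k$. As $k\to\infty$, the $P_k$-paths of a fixed length converge to the $G$-orbit whenever this orbit avoids $\ol W$. By Fatou's lemma, the bound $2/\tau_i$ also holds on $\ce$ for such $G$-orbits.

Apply the Borel--Cantelli lemma for each pair $(N,a)$, then Fubini's theorem and Lemma \ref{l_N}. For almost every environment in $\ce$, almost every $G$-orbit avoiding $W$ satisfies \eqref{e_lln} for all large $i$. Consecutive time ranges in \eqref{e_lln} share an endpoint, and $\sum1/\tau_i<\infty$. Hence $\delta^n_{x,G}$ converges.

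There are at most $N$ distinct limits. Indeed, among $N+1$ such orbits, some pair has the same index $l$ for infinitely many $i$, and so has the same limit. This proves (1).

For (2), let $\mu$ be an ergodic measure of $G$ outside $W$. Its orbits are $u_j^2$-pseudo-orbits of $g_j$. For fixed $n$, submultiplicativity and $(\mathrm I_j)$ give
\[
\frac1n\int\log\|Dg_j(G^{n-1}x)\cdots Dg_j(x)\|\,d\mu\ge\lambda-o(1)\qquad(j\to\infty).
\]
Since $Dg_j\to DG$ uniformly, the largest exponent of $\mu$ is at least $\lambda$. The ergodic measures in $W$ are carried by finitely many hyperbolic periodic orbits. This completes the proof.
\end{proof}

\appendix

\section{Neutral measures with a dominated line}

We prove here the result used in Lemma \ref{l_value}. It belongs to a line of theorems due to Ma\~n\'e \cite{Ma85} in dimension one and to Pujals and Sambarino \cite{PS00,PS09} on surfaces and in sectionally dissipative regions. A general result on uniform expansion has been announced by Crovisier, Pujals and Sambarino; we do not use it. The distortion estimates at hyperbolic times follow \cite{PS00,CY17}.

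\begin{thm}\label{t_neutral}
Let $f$ be a $C^2$-diffeomorphism whose periodic orbits are hyperbolic. Let $\mu$ be an ergodic measure with largest exponent zero, whose support $\Lambda$ has a dominated splitting $E\oplus F$ with $\dim F=1$. Then $\Lambda$ is a finite union of normally attracting circles.
\end{thm}
\begin{proof}
The measure $\mu$ has no atoms, so $\Lambda$ contains no sink. Thus every invariant measure on $\Lambda$ has non-negative exponent along $F$. Put $a_k(x)=\|Df^k|F_x\|$ for $k\in\zz$. For $k\geq0$, these numbers decay at most subexponentially, uniformly in $x$. Hence $\|Df^k|E\|/a_k^2\to0$ exponentially, and there is a continuous, locally invariant family of $C^2$-plaques tangent to $F$ \cite{HPS77,PS00}. Choose a metric with $\|Df|E\|\le\kappa^2\|Df|F\|$ for some $\kappa<1$ \cite{Go07}, and fix a small $\eta>0$.

\smallskip
\emph{Step 1: $S(n)=\min_{x\in\Lambda}\sum_{0\le k<n}a_k(x)$ tends to infinity.}
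By compactness, it suffices to exclude $\sum_{k\ge0}a_k(x)<\infty$. Domination gives $\|Df^{n-k}(f^kx)\|\le Ca_n/a_k$. So the distances $\delta_n$ from a nearby orbit satisfy
\[
\delta_n\le Ca_n\Bigl(\delta_0+\sum_{k<n}\delta_k^2/a_k\Bigr).
\]
If the series converged, induction would give $\delta_n\le2C\delta_0a_n$ for small $\delta_0$. The iterates of a ball of positive $\mu$-measure would then shrink to points. By recurrence the ball would be attracted to a periodic orbit, a contradiction.

\smallskip
\emph{Step 2: rectangles.}
Let $I$ be an arc containing $y\in\Lambda$ in the plaque of $y$. Put $I_k=f^{-k}(I)$ and $\Sigma_n=\sum_{k\le n}|I_k|$. While $|I_k|\le\eta$, the distortion is at most $e^{C\Sigma_n}$. Therefore
\begin{equation}\label{e_shrink}
|I_k|\le e^{C\Sigma_k}\Sigma_k/S(k).
\end{equation}
Call $k$ \emph{hyperbolic} if $\prod_{t<l}\|Df|E_{f^{t-k}y}\|\le\kappa^l$ for all $l\le k$. If $k$ is not hyperbolic, domination gives $|I_k|\le\kappa^{l/2}|I_{k-l}|$ for some $l\geq1$. Hence $\Sigma_n$ is at most $C$ times the sum of $|I_k|$ over hyperbolic $k\le n$.

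Foliate a neighborhood of $I$ by discs tangent to the cone around $E$, and pull them back by $f^k$. For hyperbolic $k$, we obtain discs of uniform radius through the points of $I_k$, whose $l$-th iterates have radius at most $\eta\kappa^{l/2}$ for $l\le k$. Let $\Pi_k$ be their union. At two points of one disc, the expansions by $f^k$ of directions in the cone around $F$ are comparable, because both the points and the directions converge exponentially. So the holonomies have bounded distortion, and
\begin{equation}\label{e_rect}
\mathrm{Leb}(\Pi_k)\ge|I_k|/C.
\end{equation}

\smallskip
\emph{Step 3: no non-periodic $z\in\Lambda$ has $\sum_{k\ge0}a_{-k}(z)<\infty$.}
Suppose that such a point exists. By the distortion estimate, a short arc $J$ around $z$ has $\sum_k|f^{-k}(J)|\le\eta/2$. We may assume that $J$ is disjoint from all its iterates. Indeed, otherwise the backward orbit of $z$ converges to a periodic orbit, and a shorter arc has this property.

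We claim that $\Sigma_n\le K_0$ for all $n$, if $y$ is near $z$ and $I$ is near $J$. Here $K_0$ is a large constant depending only on Step 2. Take $k_0$ large, and $y$ so near $z$ that $\Sigma_{k_0}\le\eta$. Suppose inductively that $\Sigma_{n-1}\le K_0$. By \eqref{e_shrink}, the lengths stay below $\eta$ up to time $n$. So $\Sigma_n\le K_0+1$, and the distortion is bounded by some $H=H(K_0)$.

Call a hyperbolic time $l\in[k_0,n]$ \emph{new} if $\Pi_l$ is disjoint from the earlier $\Pi_k$ with $k\ge k_0$. By \eqref{e_rect}, the new times contribute at most $C$ to $\Sigma_n$. Suppose that $\Pi_l$ meets an earlier $\Pi_k$, and put $p=l-k$. Then $I_p$ comes within $2\eta\kappa^{k_0/2}$ of $I$. Call any $p\geq1$ with this property a \emph{return}. Comparing expansions through the common point gives
\[
|I_l|\le CH^2|I_k|\,|I_p|/|I|.
\]
So the hyperbolic times which are not new contribute at most
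\begin{equation}\label{e_old}
CH^2|I|^{-1}\Sigma_n\sum_{\text{returns }p\le n}|I_p|.
\end{equation}

Given $p_0$, we can arrange that returns are larger than $p_0$ and more than $p_0$ apart. To see this, let $\delta$ be the distance from $J$ to $\bigcup_{1\le k\le p_0}f^k(J)$. By \eqref{e_shrink}, there is $p_1\ge p_0$ with $|I_p|<\delta/2$ for $p\ge p_1$. For large $k_0$ and $y$ near $z$, there is no return up to $p_1$. Two returns $p<p'\le p+p_0$ would make $I_p$ pass near both $J$ and $f^{p'-p}(J)$, which is impossible.

The $p_0$ arcs $I_p,I_{p-1},\dots$ have total length at least $S(p_0)|I_p|/H$. So the sum in \eqref{e_old} is at most $H\Sigma_n/S(p_0)$. By Step 1, \eqref{e_old} is less than $1$ for large $p_0$. Thus $\Sigma_n\le K_0$, proving the claim.

It follows that $a_{-k}(y)\to0$ on a set of positive $\mu$-measure. This contradicts Atkinson's theorem \cite{At76}: Birkhoff sums of a function with mean zero over an ergodic measure return near $0$ infinitely often, almost everywhere.

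\smallskip
\emph{Step 4: conclusion.}
No ergodic measure on $\Lambda$ has positive exponent along $F$. If it had no atoms, a typical point would contradict Step 3. If it were periodic, so would a point of $\Lambda$ on its unstable manifold and off the orbit. Hence all exponents along $F$ vanish and $E$ is uniformly contracted. By Ruelle's inequality, $f|\Lambda$ has zero entropy.

Let $\Lambda_0\subset\Lambda$ be a minimal set. It contains no periodic orbit. It meets local stable manifolds in totally disconnected sets, since backward iterates of a non-trivial stable continuum would give positive entropy. So each $x\in\Lambda_0$ has arbitrarily small open neighborhoods $U$ in $\Lambda_0$ whose boundary misses $W^s_{\rm loc}(x)$. The projection $\varpi(U)$ along stable manifolds to the plaque of $x$ is then closed near $x$. We claim that it is a neighborhood of $x$.

Otherwise some $z\in U$ projects to an endpoint of a complementary interval. Let $I$ be a short arc in the plaque of $z$, starting at $z$ and pointing into this gap. Construct the $\Pi_k$ from a foliation containing $W^s_{\rm loc}(z)$. For large $k_0$, no point $w$ lies in three of the $\Pi_k$ with $k\ge k_0$.

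To prove this, take a curve through $w$ tangent to the cone around $F$. Let $c_k$ be its intersection with the stable manifold of $f^{-k}(z)$. These points are distinct, since $\Lambda_0$ has no periodic orbit. Among three of them, some $c_l$ lies in a segment $(c_k,w]$. Applying $f^k$ shows that $f^{k-l}(z)$ belongs to $U$ and projects into the gap, which is absurd.

Now take $I$ so short that $\Sigma_{k_0}\le\eta$. By \eqref{e_rect} and \eqref{e_shrink}, $\Sigma_n$ is bounded. This contradicts Step 3 and proves the claim.

Suppose that two points of $\Lambda_0$ lie on one local stable manifold. By the claim, all points of some non-empty open subset of $\Lambda_0$ have such a partner at a definite distance. By minimality, every backward orbit visits this subset with bounded gaps. Choosing at well-separated visits whether to switch to the partner gives exponentially many separated orbit segments. This contradicts zero entropy.

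Thus each strong stable manifold of a point of $\Lambda_0$ meets $\Lambda_0$ only once. By \cite{BC16}, such a set lies in a locally invariant $C^1$-submanifold tangent to $F$. By the claim, it is open in that submanifold. So $\Lambda_0$ is a finite union of normally attracting circles. Its basin has positive $\mu$-measure, and therefore $\Lambda=\Lambda_0$.
\end{proof}

\end{document}
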